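\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.5cm]{geometry}
\usepackage{enumitem}
\usepackage{hyperref}
\setlist[enumerate]{label=\textup{(\roman*)},leftmargin=*}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{fmtheorem}{Theorem}
\newtheorem*{question}{Question}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\DeclareMathOperator{\Diff}{Diff}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Jac}{Jac}
\newcommand{\id}{\mathrm{id}}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\eps}{\varepsilon}

\begin{document}
\title{Local rigidity of isometric actions loses exactly one logarithm}
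\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that no isometric action with infinite image of a finitely generated group on a closed manifold is locally rigid in $\Diff^r$, for any finite $r\geq1$. Hence the loss of derivatives in the Fisher--Margulis rigidity theorem for groups with property $(T)$ cannot be removed. For these groups and $r>1$ we determine the loss: there is always a conjugacy that misses the class $C^r$ by at most one logarithm, and no smaller loss is possible in general. In class $C^1$ the perturbed actions need not preserve any continuous Riemannian metric. As a consequence, the invariant-metric form of Zimmer's conjecture does not extend to $C^1$ actions.
\end{abstract}
\maketitle

\section{Introduction}\label{sec:intro}

Let $M$ be a closed connected smooth Riemannian manifold of dimension $d\geq1$, and let $\Gamma$ be a group with a finite symmetric generating set $S$. A $C^r$ action of $\Gamma$ on $M$ is a homomorphism
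\[
 \sigma:\Gamma\longrightarrow\Diff^r(M).
\]
Here $r\in[1,\infty)$, and $C^r$ is the usual H\"older class when $r$ is not an integer. Two actions are $C^r$-close if the images of the elements of $S$ are $C^r$-close. An action is \emph{locally rigid in $\Diff^r(M)$} if every sufficiently $C^r$-close action is conjugate to it by a $C^r$ diffeomorphism near the identity. This is Weil's notion of local rigidity, with $\Diff^r(M)$ in place of a Lie group.

Isometric actions offer no hyperbolicity with which to build a conjugacy, so their rigidity has to come from the group. The basic result in this direction concerns groups with Kazhdan's property~$(T)$.

\begin{fmtheorem}[Fisher--Margulis {\cite[Theorem~1.1]{FM05}}]
Let $\Gamma$ have property $(T)$, let $\pi$ be a smooth isometric action of $\Gamma$ on $M$, and let $r>1$ and $\kappa>0$. Every $C^r$ action sufficiently $C^r$-close to $\pi$ is conjugate to $\pi$ by a $C^{r-\kappa}$ diffeomorphism near the identity. Moreover, $\pi$ is locally rigid in $\Diff^\infty(M)$.
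\end{fmtheorem}

Fisher and Margulis note that local rigidity in $\Diff^r(M)$ is exactly the case $\kappa=0$, which their theorem leaves undecided. There is a reason to hope that it holds. Property $(T)$ rules out small divisors, and the linearized conjugacy equation can be solved in every Sobolev space $H^s$ with no loss of derivatives.

\begin{question}
Are isometric actions of groups with property $(T)$ locally rigid in $\Diff^r(M)$ for finite $r$? If they are not, how much regularity does the conjugacy lose?
\end{question}

In this paper we answer both questions. Local rigidity in $\Diff^r(M)$ fails for every finite $r$ and every isometric action with infinite image. For $r>1$, the loss is exactly one logarithm in the modulus of continuity of the top derivative. For $r=1$, the failure is more severe, since even the invariant metric can be destroyed.

\subsection{Statement of the main results}

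We write $|\gamma|$ for the word length of $\gamma\in\Gamma$ with respect to $S$. Smooth means $C^\infty$, and volume refers to the Riemannian measure. We decompose the regularity as
\begin{equation}\label{eq:k-alpha}
 r=k+\alpha,\qquad k\in\{0,1,2,\dots\},\qquad 0<\alpha\leq1.
\end{equation}
In particular, $k=r-1$ and $\alpha=1$ when $r$ is an integer.

The first theorem needs no assumption on the group other than finite generation.

\begin{theorem}\label{thm:A}
Let $\pi$ be a smooth isometric action of $\Gamma$ on $M$ with infinite image, and let $r\in[1,\infty)$. Every $C^r$-neighborhood of $\pi$ contains a $C^r$ action $\sigma$ such that
\begin{equation}\label{eq:unbounded}
 \sup_{\gamma\in\Gamma}\|\sigma(\gamma)\|_{C^r}=\infty.
\end{equation}
In particular, $\sigma$ is not $C^r$-conjugate to any smooth isometric action, and $\pi$ is not locally rigid in $\Diff^r(M)$.
\end{theorem}

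\begin{remark}\label{rem:generic}
The action $\sigma$ is a $C^r$-limit of smooth conjugates of $\pi$, and it preserves volume if $d\geq2$. The same is true of the actions in Theorems~\ref{thm:B}(ii) and~\ref{thm:C} below. In each case the conclusion holds for a Baire generic limit of this kind.
\end{remark}

To measure the loss, let $r>1$, so that $k\geq1$. A \emph{modulus} is a continuous, increasing, concave function $\mu$ on $[0,\infty)$ with $\mu(0)=0$. A map is of class $C^{k,\mu}$ if it is $C^k$ and its derivatives of order $k$ have modulus of continuity at most $C\mu$. We say that it is of class $C^{r,\log}$ if it is $C^k$ and these derivatives have modulus of continuity at most
\[
 C\,t^\alpha\log(e+1/t).
\]
For an integer $r$, this means that the derivatives of order $r-1$ are log-Lipschitz.

\begin{theorem}\label{thm:B}
Let $\Gamma$ have property $(T)$, let $\pi$ be a smooth isometric action of $\Gamma$ on $M$, and let $r\in(1,\infty)$.
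\begin{enumerate}
\item Every $C^r$ action that is $C^1$-conjugate to $\pi$ is conjugate to $\pi$ by a diffeomorphism of class $C^{r,\log}$. This applies to every $C^r$ action sufficiently $C^r$-close to $\pi$.
\smallbreak
\item Assume that $\pi$ has infinite image, and let $\mu$ be a modulus with
\begin{equation}\label{eq:mu}
 \lim_{t\to0}\frac{\mu(t)}{t^\alpha\log(1/t)}=0.
\end{equation}
Then every $C^r$-neighborhood of $\pi$ contains a $C^r$ action that is not conjugate to $\pi$ by any diffeomorphism of class $C^{k,\mu}$.
\end{enumerate}
\end{theorem}

Part (i) improves the conclusion of the Fisher--Margulis theorem, and part (ii) shows that the improvement is optimal. The conjugacies excluded in (ii) are not assumed to be near the identity.

The picture changes in class $C^1$. For a $C^1$ action $\sigma$, set
\[
 G_n(\sigma):=\max_{|\gamma|\leq n}\ \max_{x\in M}\|D_x\sigma(\gamma)\|.
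\]
This sequence is bounded if $\sigma$ preserves a continuous Riemannian metric. The action is said to have \emph{uniform subexponential growth of derivatives} if $\frac1n\log G_n(\sigma)\to0$.

\begin{theorem}\label{thm:C}
Let $\pi$ be a smooth isometric action of $\Gamma$ on $M$ with infinite image, and let $a_n\geq1$ satisfy $\frac1n\log a_n\to0$. Every $C^1$-neighborhood of $\pi$ contains a $C^1$ action $\sigma$ with uniform subexponential growth of derivatives such that
\[
 \limsup_{n\to\infty}\frac{G_n(\sigma)}{a_n}=\infty.
\]
In particular, $\sigma$ preserves no continuous Riemannian metric.
\end{theorem}

This has a consequence for the Zimmer program. Let $\Gamma$ be a lattice in a connected simple Lie group with finite center and real rank at least two. Suppose that $\dim M$ is smaller than the least dimension of a nontrivial real representation of the Lie algebra. Zimmer's conjecture \cite{Zim86,BFH} predicts that every volume-preserving smooth action of $\Gamma$ on $M$ preserves a Riemannian metric. For $\mathrm{SL}(n,\C)$ with $n\geq3$, the dimension bound reads $\dim M<2n$.

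\begin{corollary}\label{cor:zimmer}
For every $n\geq3$, there are a cocompact lattice in $\mathrm{SL}(n,\C)$ and a volume-preserving $C^1$ action of this lattice on the sphere $\mathbb S^{2n-1}$ that preserves no continuous Riemannian metric.
\end{corollary}

\begin{remark}
The corollary does not contradict the conjecture for smooth actions. Nor does it concern the other form of the conjecture, according to which actions in still lower dimension have finite image.
\end{remark}

\subsection{Previous results and related questions}

The perturbation theory of isometric actions of rigid groups began with Zimmer. He showed that ergodic volume-preserving perturbations preserve a Riemannian metric, first for higher-rank lattices \cite{Zim84} and later for groups with property $(T)$ \cite{Zim87}. Benveniste \cite{Ben} proved local rigidity in $\Diff^\infty(M)$ for cocompact higher-rank lattices. The work closest to ours is that of Fisher and Margulis \cite{FM05}, who treated all groups with property $(T)$ and finite regularity. Their foliated version of the theorem is a main ingredient in the local rigidity of quasi-affine actions of higher-rank lattices \cite{FM09}. A survey is given in \cite{Fis}. All these results give sufficient conditions for rigidity, and we know of no earlier example showing that a loss is necessary under property $(T)$.

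Whether a conjugacy loses derivatives depends on the action. For a rotation of the circle there is a loss, which is governed by the arithmetic of the rotation number \cite{Her}. By contrast, Ghys \cite{Ghy} proved that a $C^r$ action of a surface group on the circle with maximal Euler number, $r\geq3$, is $C^r$-conjugate to a Fuchsian action. The loss found here occurs in the presence of a spectral gap. Its source is the elementary fact that an infinite Cayley graph carries unbounded Lipschitz functions, that is, the first $\ell^\infty$-cohomology of an infinite finitely generated group does not vanish.

In their work on Zimmer's conjecture, Brown, Fisher and Hurtado \cite{BFH} showed that a $C^2$ action of a group with strong property $(T)$ preserves a continuous metric as soon as it has uniform subexponential growth of derivatives. Higher-rank cocompact lattices have strong property $(T)$, so Theorem~\ref{thm:C} shows that this implication is false for $C^1$ actions. Brown, Damjanovi\'c and Zhang \cite{BDZ} have nevertheless obtained finiteness theorems for $C^1$ actions of lattices, in dimensions lower than that of Corollary~\ref{cor:zimmer}.

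Several classical ideas enter our proofs. We work in the closure of a smooth conjugacy class, following Anosov and Katok \cite{AK} and the Baire category version of their method due to Fathi and Herman \cite{FH}. For a single $C^1$ diffeomorphism, conjugations spread along a long piece of orbit were used to create large derivatives by Bonatti, Crovisier and Wilkinson \cite{BCW}. The passage from a spectral gap to logarithmic word length is due to Harrow, Recht and Chuang \cite{HRC}. The exponential separation of words with algebraic entries appears in Gamburd, Jakobson and Sarnak \cite{GJS}, and the rigidity of finite-dimensional unitary representations under property $(T)$ goes back to Wang \cite{Wan}. The averaging of a conjugacy over a compact group is the method of Palais \cite{Pal70}. We give the short proofs of these facts in the form that we need.

\subsection{Ideas of the proofs}

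Take a vector field $V_B$ supported in a ball $B$ of tiny radius $t$, with amplitude $t^r$, so that its $C^r$ norm is of order one. If $t$ is small, the images of $B$ under the elements of length at most $R$ are disjoint. We place a copy of $V_B$ on each image $gB$, with weight $\eps(R-|g|)$, and we let $h$ be the time-one map of the resulting field. A generator only sees the difference of two neighboring weights. Conjugation by $h$ therefore moves each generator by $O(\eps)$ in $C^r$, whatever the value of $R$. An element of length $R$ sees the full weight $\eps R$. Letting $R\to\infty$ and applying the Baire category theorem gives Theorem~\ref{thm:A}.

When $r>1$, the field $V_B$ is very small in $C^1$, and its flow for time $\eps R$ produces a distortion that is linear in $R$. Under property $(T)$, we show that the radius can be taken as large as $t=e^{-CR}$. The distortion at scale $t$ is then of order $\log(1/t)$, which gives Theorem~\ref{thm:B}(ii). When $r=1$, the derivative of the flow grows exponentially in $R$, and we obtain Theorem~\ref{thm:C}.

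The upper bound in Theorem~\ref{thm:B} reverses this reasoning. For an action that is $C^1$-conjugate to $\pi$, we prove that the $C^r$ norm of $\sigma(\gamma)$ grows at most linearly in $|\gamma|$. By property $(T)$, every element of the compact group $K=\overline{\pi(\Gamma)}$ lies within distance $t$ of a word of length $O(\log(1/t))$. These two facts imply that $\sigma$ extends to an action of $K$ that is bounded in $C^{r,\log}$. An average over $K$ then yields a conjugacy in the same class.

\subsection{Organization of the paper}

Section~\ref{sec:lemma} contains the basic perturbation. Theorem~\ref{thm:A} is derived from it in Section~\ref{sec:A}. The two halves of Theorem~\ref{thm:B} occupy Section~\ref{sec:B}, and the class $C^1$ is treated in Section~\ref{sec:C}. In Section~\ref{sec:further} we discuss the regularity of invariant metrics and extend the non-rigidity statement to some actions that are not isometric.

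\section{Perturbation lemma}\label{sec:lemma}

\subsection{Notation and standard estimates}

Let $\pi$ be a smooth isometric action and set $\Lambda:=\pi(\Gamma)$. For $g\in\Lambda$, we denote by $|g|$ the least length of a $\gamma\in\Gamma$ with $\pi(\gamma)=g$. The closure $K$ of $\Lambda$ in the isometry group of $M$ is a compact Lie group acting smoothly on $M$. By the Mostow--Palais equivariant embedding theorem \cite{Mos,Pal57}, we may assume that
\[
 M\subset\R^N,\qquad K\subset O(N),
\]
and that $K$ acts on $M$ by restriction. The Riemannian metric need not be the induced one. We write $|x-y|$ for the Euclidean distance and $\|g-g'\|$ for the operator norm. Since $M$ is connected, an element of $K$ that fixes a point $x\in M$ and every vector of $T_xM$ is the identity.

Let $\Pi$ be the nearest-point projection onto $M$, defined on a $K$-invariant tubular neighborhood. It commutes with $K$. For a map $u:M\to\R^N$ and $x\in M$, we let $D^ju(x)$ be the $j$th derivative of $u\circ\Pi$ at $x$. With this convention, the usual chain rule applies to compositions of maps of $M$, and composition on either side with an element of $K$ preserves all the norms. For $k\geq1$ and a modulus $\mu$, we set
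\[
 \|u\|_{k,\mu}:=\|u\|_{C^k}+\sup_{x\neq y}\frac{|D^ku(x)-D^ku(y)|}{\mu(|x-y|)}.
\]
On $C^r$ maps with $r>1$, the $C^r$ norm is equivalent to this norm with $\mu(t)=t^\alpha$.

We will use three standard facts.
\begin{enumerate}[label=\textup{(F\arabic*)}]
\item\label{F1} The norm $\|u\circ v\|_{k,\mu}$ is bounded in terms of $\|u\|_{k,\mu}$ and $\|v\|_{k,\mu}$. The inverse of a diffeomorphism of class $C^{k,\mu}$ is of class $C^{k,\mu}$.
\item\label{F2} If $H$ is a smooth diffeomorphism, the map $f\mapsto HfH^{-1}$ is continuous in the $C^r$ topology.
\item\label{F3} The following interpolation inequalities hold:
\[
 \|w\|_{C^r}\leq C\|w\|_{C^k}^{1-\alpha}\|w\|_{C^{k+1}}^{\alpha},\qquad
 \|w\|_{C^k}\leq C\|w\|_{C^0}^{\alpha/r}\|w\|_{C^r}^{k/r}.
\]
\end{enumerate}
Composition is continuous in the $C^r$ topology at any pair of smooth maps. Thus $C^r$-closeness to $\pi$ on $S$ implies $C^r$-closeness on any given finite subset of $\Gamma$, and our neighborhoods of $\pi$ agree with those in \cite{FM05}.

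\subsection{The perturbation}

Fix a chart that identifies an open subset of $M$ with $B(0,3)\subset\R^d$, and in which the volume is a constant multiple of the Lebesgue measure. To obtain one, start with any chart, replace the first coordinate by the primitive of the volume density in that variable, and rescale.

Fix also a smooth vector field $V$ with compact support in the unit ball of $\R^d$, such that $V(0)=0$ and $-1$ is an eigenvalue of $DV(0)$. If $d\geq2$, we take it divergence free. For instance, let $V=(\partial_2\zeta,-\partial_1\zeta,0,\dots,0)$ with $\zeta=-y_1y_2$ near the origin.

For a ball $B=B(x_0,t)$ in the chart, with $|x_0|<1$ and $0<t\leq1$, we define
\[
 V_B(x):=t^rV\Big(\frac{x-x_0}t\Big).
\]
We extend $V_B$ by zero to $M$ and denote its flow by $\Phi_B^\tau$. If $\Psi^\theta$ is the flow of $V$, then
\begin{equation}\label{eq:scaling}
 \Phi_B^\tau(x_0+ty)=x_0+t\,\Psi^{\theta}(y),\qquad \theta=\tau t^{r-1}.
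\end{equation}

Given an integer $R\geq1$, we call $B$ \emph{$R$-admissible} if the sets $gB$, with $g\in\Lambda$ and $|g|\leq R$, are pairwise disjoint. The fixed set of a nontrivial element of $K$ is closed and nowhere dense, so we can choose $x_0$ with trivial stabilizer in $\Lambda$. For each $R$, every sufficiently small ball centered at this point is $R$-admissible.

\begin{lemma}\label{lem:perturbation}
Let $r\geq1$. There is a constant $C_1$ with the following property. For every $R\geq1$, every $R$-admissible ball $B$ and every $0<\eps\leq1$, there is a smooth diffeomorphism $h$ of $M$, preserving volume if $d\geq2$, such that:
\begin{enumerate}
\item $\|hsh^{-1}-s\|_{C^r}\leq C_1\eps$ for every $s\in\pi(S)$.
\item $hgh^{-1}=g\circ\Phi_B^{-\eps R}$ on $B$ for every $g\in\Lambda$ with $|g|=R$.
\end{enumerate}
\end{lemma}

\begin{proof}
Set $u(g):=\max\{R-|g|,0\}$, and let $h$ be the time-one map of the vector field
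\begin{equation}\label{eq:tent}
 X:=\eps\sum_{g\in\Lambda}u(g)\,g_*V_B.
\end{equation}
This field is smooth, and it is divergence free if $d\geq2$. We have $h=\Phi_B^{\eps R}$ on $B$, and $h=\id$ on $gB$ when $|g|=R$. This proves (ii).

Let $s\in\pi(S)$. The diffeomorphism $s^{-1}hs$ is the time-one map of $\eps\sum_gu(sg)\,g_*V_B$. Both this sum and \eqref{eq:tent} involve only elements with $|g|\leq R$. The corresponding fields $g_*V_B$ have disjoint supports, so they commute. Therefore $s^{-1}hsh^{-1}$ is the time-one map of $\sum_{|g|\leq R}\tau_g\,g_*V_B$, where
\[
 \tau_g:=\eps\big(u(sg)-u(g)\big),\qquad |\tau_g|\leq\eps.
\]
As an identity between maps from $M$ to $\R^N$, this gives
\begin{equation}\label{eq:difference}
 hsh^{-1}-s=\sum_{|g|\leq R}sg\circ(\Phi_B^{\tau_g}-\id)\circ g^{-1}.
\end{equation}
The terms of this sum have disjoint supports.

For $|\tau|\leq1$, formula \eqref{eq:scaling} shows that in the chart
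\[
 (\Phi_B^\tau-\id)(x_0+ty)=\tau t^rZ(y),
\]
where $Z$ is supported in the unit ball and each of its derivatives is bounded uniformly in $\tau$ and $B$. The same representation holds for $\Phi_B^\tau-\id$ as a map into $\R^N$. To see this, apply the identity
\[
 \iota(x+w)-\iota(x)=\int_0^1D\iota(x+\lambda w)w\,d\lambda
\]
to the parametrization $\iota$ of the chart. It follows from \eqref{eq:difference} that
\[
 \|hsh^{-1}-s\|_{C^j}\leq C\eps t^{r-j},\qquad 0\leq j\leq k+1,
\]
with $C$ independent of $R$, $B$ and $\eps$. The first inequality in \ref{F3} now gives (i).
\end{proof}

The next lemma bounds from below the distortion of the map that appears in part (ii). Its derivatives are computed in the chart.

\begin{lemma}\label{lem:distortion}
Let $B=B(x_0,t)$ and $\tau>0$.
\begin{enumerate}
\item If $r=1$, then $\|D\Phi_B^{-\tau}(x_0)\|\geq e^\tau$.
\item If $r>1$, there are constants $c_0,\theta_0>0$, depending only on $V$ and $r$, such that
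\[
 \sup_{x,x'\in B}|D^k\Phi_B^{-\tau}(x)-D^k\Phi_B^{-\tau}(x')|\geq c_0\tau t^\alpha
 \qquad\text{whenever }\tau t^{r-1}\leq\theta_0.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
For $r=1$, we have $D\Phi_B^{-\tau}(x_0)=\exp(-\tau DV(0))$, which has the eigenvalue $e^\tau$.

Let $r>1$. As $V$ is nonzero and compactly supported, there are points $y,y'$ in the unit ball with
\[
 2c_0:=|D^kV(y)-D^kV(y')|>0.
\]
Moreover, $\Psi^{-\theta}=\id-\theta V+O(\theta^2)$ in $C^k$, and $D^k\id$ is constant because $k\geq1$. Hence
\[
 |D^k\Psi^{-\theta}(y)-D^k\Psi^{-\theta}(y')|\geq c_0\theta
\]
for all small $\theta>0$. By \eqref{eq:scaling}, the corresponding difference for $\Phi_B^{-\tau}$ is at least $t^{1-k}c_0\tau t^{r-1}=c_0\tau t^\alpha$.
\end{proof}

\section{Construction of non-conjugate actions. Proof of Theorem~\ref{thm:A}.}\label{sec:A}

Assume that $\Lambda$ is infinite, so that it contains elements of every length. Consider the actions $H\pi H^{-1}$, where $H$ is a smooth diffeomorphism of $M$, which we require to preserve volume if $d\geq2$. Identify each action with the tuple of images of the generators, and let $\mathcal X^r$ be the closure of this family in the Banach space $C^r(M,\R^N)^S$.

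The relations of $\Gamma$, including the relations $ss^{-1}=1$, pass to uniform limits. Thus every element of $\mathcal X^r$ is a $C^r$ action, and it preserves volume if $d\geq2$. The space $\mathcal X^r$ is a complete metric space containing $\pi$. In particular, each of its residual subsets meets every $C^r$-neighborhood of $\pi$.

\begin{proposition}\label{prop:baire}
Let $r>1$ and let $\mu$ be a modulus. Suppose that for each $R\geq1$ there is an $R$-admissible ball of radius $t_R$, and that
\begin{equation}\label{eq:radii}
 R\,t_R^{r-1}\longrightarrow0,\qquad \frac{R\,t_R^\alpha}{\mu(t_R)}\longrightarrow\infty
 \qquad\text{as }R\to\infty.
\end{equation}
Then the actions $\sigma\in\mathcal X^r$ with $\sup_\gamma\|\sigma(\gamma)\|_{k,\mu}=\infty$ form a residual set. None of them is conjugate to a smooth isometric action by a diffeomorphism of class $C^{k,\mu}$.
\end{proposition}

\begin{proof}
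For each positive integer $L$, let
\[
 E_L:=\{\sigma\in\mathcal X^r:\|\sigma(\gamma)\|_{k,\mu}\leq L\text{ for all }\gamma\in\Gamma\}.
\]
If $\sigma_n\to\sigma$ in $\mathcal X^r$, then $\sigma_n(\gamma)\to\sigma(\gamma)$ in $C^k$ for each $\gamma$. The norm $\|\cdot\|_{k,\mu}$ is lower semicontinuous under this convergence, so $E_L$ is closed.

Suppose that $E_L$ has nonempty interior. By the definition of $\mathcal X^r$, this interior contains a smooth conjugate $H\pi H^{-1}$. By \ref{F2} and Lemma~\ref{lem:perturbation}(i), we can fix $\eps\in(0,1]$ so that
\begin{equation}\label{eq:stays}
 Hh\,\pi\,h^{-1}H^{-1}\in E_L
\end{equation}
for every $h$ given by that lemma with this value of $\eps$. The essential point is that $\eps$ does not depend on $R$ or on the admissible ball.

From \eqref{eq:stays} and \ref{F1} we get $\|hgh^{-1}\|_{k,\mu}\leq L'$ for all $g\in\Lambda$, where $L'$ does not depend on $h$. Take $B$ to be the $R$-admissible ball of radius $t_R$, and choose $g$ with $|g|=R$. By Lemma~\ref{lem:perturbation}(ii), we have $\Phi_B^{-\eps R}=g^{-1}(hgh^{-1})$ on $B$. Passing to the chart and using the concavity of $\mu$, we obtain
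\[
 \sup_{x,x'\in B}|D^k\Phi_B^{-\eps R}(x)-D^k\Phi_B^{-\eps R}(x')|\leq L''\mu(t_R),
\]
with $L''$ independent of $R$. For large $R$, the first condition in \eqref{eq:radii} allows us to apply Lemma~\ref{lem:distortion}(ii). It yields
\[
 c_0\eps R\,t_R^\alpha\leq L''\mu(t_R),
\]
which contradicts the second condition. Each $E_L$ is therefore nowhere dense, and the first assertion follows.

For the second, let $\pi'$ be a smooth action preserving a smooth Riemannian metric. Its image lies in a compact Lie group acting smoothly, so it is bounded in $C^{k+1}$. If $\varphi$ is a diffeomorphism of class $C^{k,\mu}$, then \ref{F1} shows that the maps $\varphi\pi'(\gamma)\varphi^{-1}$ are bounded in $C^{k,\mu}$, uniformly in $\gamma$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:A}]
Let $r>1$ and take $\mu(t)=t^\alpha$. Admissible balls can be chosen arbitrarily small, so we may arrange that $R\,t_R^{r-1}\to0$. The second condition in \eqref{eq:radii} is automatic. Proposition~\ref{prop:baire} then gives actions arbitrarily close to $\pi$ that satisfy \eqref{eq:unbounded} and are not $C^r$-conjugate to a smooth isometric action.

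The case $r=1$ is Theorem~\ref{thm:C} with $a_n=1$, which we prove in Section~\ref{sec:C}.
\end{proof}

\section{The logarithmic loss. Proof of Theorem~\ref{thm:B}.}\label{sec:B}

In this section $r>1$ and $\Gamma$ has property $(T)$. We use the following form of this property \cite[Section~1.1]{BHV}. There is $\kappa_0>0$ such that, for every unitary representation of $\Gamma$ on a Hilbert space $\mathcal H$ and every $v\in\mathcal H$,
\begin{equation}\label{eq:T}
 \max_{s\in S}\|s\cdot v-v\|\geq\kappa_0\dist(v,\mathcal H^\Gamma),
\end{equation}
where $\mathcal H^\Gamma$ is the subspace of invariant vectors.

\subsection{Density and separation of words}

The words of length at most $n$ are both exponentially dense in $K$ and exponentially separated. Density will give the upper bound in Theorem~\ref{thm:B}, and separation the lower bound.

\begin{lemma}\label{lem:density}
There is a constant $C$ such that, for every $g\in K$ and every integer $j\geq1$, some $\gamma\in\Gamma$ satisfies
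\[
 |\gamma|\leq Cj,\qquad \|\pi(\gamma)-g\|\leq2^{-j}.
\]
\end{lemma}

\begin{proof}
Let $m$ be the normalized Haar measure of $K$, and let $\Gamma$ act on $L^2(K)$ by left translations. The invariant functions are the constants, since $\Lambda$ is dense. The operator
\[
 AF:=\frac12F+\frac1{2|S|}\sum_{s\in S}s\cdot F
\]
is self-adjoint and nonnegative, and it satisfies
\[
 \langle F-AF,F\rangle=\frac1{4|S|}\sum_{s\in S}\|s\cdot F-F\|^2.
\]
By \eqref{eq:T}, its norm on functions of mean zero is at most some $\vartheta<1$.

Let $U:=\{b\in K:\|b-I\|\leq2^{-j-1}\}$. The group $K\subset O(N)$ is covered by $C2^{N^2j}$ translates of $U$, so $m(U)\geq c2^{-N^2j}$. Splitting each indicator function into its mean and its mean-zero part, we find
\[
 \langle A^n\mathbf1_U,\mathbf1_{gU}\rangle\geq m(U)^2-\vartheta^nm(U).
\]
The right-hand side is positive for some $n\leq Cj$. Then $\pi(\gamma)U$ meets $gU$ for some $\gamma$ with $|\gamma|\leq n$, and this implies $\|\pi(\gamma)-g\|\leq2^{-j}$.
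\end{proof}

\begin{lemma}\label{lem:diophantine}
There is $b_1>0$ such that $\|g-I\|\geq e^{-b_1|g|}$ for every $g\in\Lambda\setminus\{I\}$.
\end{lemma}

\begin{proof}
The set $\Hom(\Gamma,O(N))\subset O(N)^S$ is defined by polynomial equations with integer coefficients. Finitely many of them suffice, by Hilbert's basis theorem. The real algebraic numbers form a real closed field, so the Tarski--Seidenberg principle shows that the points with algebraic coordinates are dense in this set. Choose such a point $\pi'$ close to $\pi$.

The formula $X\mapsto\pi'(\gamma)X\pi(\gamma)^{-1}$ defines a unitary representation of $\Gamma$ on the complex $N\times N$ matrices with the Hilbert--Schmidt norm. The generators move the identity matrix very little. By \eqref{eq:T}, there is an invariant matrix close to the identity, and it is invertible if $\pi'$ is close enough to $\pi$. Hence $\pi$ and $\pi'$ are equivalent, and
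\[
 z(\gamma):=\|\pi(\gamma)-I\|_{\mathrm{HS}}^2=2N-2\tr\pi(\gamma)=2N-2\tr\pi'(\gamma).
\]

Let $E$ be a number field containing the entries of $\pi'(s)$ for all $s\in S$. Choose an integer $q\geq1$ whose product with each of these entries is an algebraic integer. If $|\gamma|=n$ and $\pi(\gamma)\neq I$, then $q^nz(\gamma)$ is a nonzero algebraic integer in $E$. All its Galois conjugates have modulus at most $C^n$, for a constant $C\geq1$ independent of $\gamma$. Its norm is a nonzero integer, and therefore
\[
 q^nz(\gamma)\geq C^{-n([E:\mathbb Q]-1)}.
\]
The lemma follows from this bound and the equivalence of matrix norms.
\end{proof}

We now transfer the separation from $K$ to an orbit in $M$.

\begin{lemma}\label{lem:admissible}
There is $b>0$ such that, for every $R\geq1$, there is an $R$-admissible ball of radius $e^{-bR}$.
\end{lemma}

\begin{proof}
For $g\in K\setminus\{I\}$, set $X_g:=(g-I)/\|g-I\|$. We claim that there is $c>0$ such that
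\begin{equation}\label{eq:jet}
 |X_gx|+\big\|X_g|_{T_xM}\big\|\geq c\qquad\text{for all }x\in M\text{ and }g\in K\setminus\{I\}.
\end{equation}
If this were false, compactness would give $g_n\to g$ in $K$ and $x\in M$ such that $X_{g_n}$ converges to a matrix $X$ of norm one that annihilates $x$ and $T_xM$. If $g\neq I$, then $g$ fixes $x$ and every vector of $T_xM$, which is impossible. If $g=I$, then $X$ belongs to the Lie algebra of $K$. The elements $\exp(\tau X)$ then fix $x$ and every vector of $T_xM$, so they all equal $I$. This forces $X=0$, again a contradiction.

Next we show that
\begin{equation}\label{eq:sublevel}
 \vol\{x\in M:|X_gx|\leq\eta\}\leq C\eta\qquad\text{for all }\eta>0,
\end{equation}
uniformly in $g$. We may assume that $\eta\leq c/2$. The maps $x\mapsto X_gx$ are uniformly bounded in $C^2(M,\R^N)$. Cover $M$ by finitely many coordinate cubes, taken from a fixed finite atlas, on which the first derivatives of these maps have sufficiently small oscillation. If a cube meets the set in \eqref{eq:sublevel}, then \eqref{eq:jet} shows that one partial derivative of one component of $X_gx$ is bounded away from zero on the whole cube, uniformly in $g$. Integrating first in that variable gives \eqref{eq:sublevel}.

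There are at most $(|S|+1)^{2R}$ elements $g\in\Lambda$ with $0<|g|\leq2R$. Take $\eta=c'(|S|+1)^{-2R}$ with $c'$ small. The corresponding sets in \eqref{eq:sublevel} cannot cover the unit ball of the chart. Choose $x_0$ in this ball and outside all of them. If $g\neq g'$ have length at most $R$, Lemma~\ref{lem:diophantine} gives
\[
 |gx_0-g'x_0|=|(g')^{-1}gx_0-x_0|\geq\eta\,\|(g')^{-1}g-I\|\geq c'(|S|+1)^{-2R}e^{-2b_1R}.
\]
The Euclidean diameter of each set $gB(x_0,t)$ is at most $Ct$. Hence $B(x_0,e^{-bR})$ is $R$-admissible for all $R\geq1$, provided $b$ is large enough.
\end{proof}

\subsection{Growth of the higher derivatives}

The next lemma does not use property $(T)$.

\begin{lemma}\label{lem:growth}
Let $r>1$, and let $\sigma$ be a $C^r$ action with $\sup_\gamma\|\sigma(\gamma)\|_{C^1}<\infty$. There are constants $C$ and $p$ such that
\[
 \|\sigma(\gamma)\|_{C^r}\leq C(1+|\gamma|)^p\qquad\text{for all }\gamma\in\Gamma.
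\]
If $\sup_\gamma\|\sigma(\gamma)\|_{C^k}<\infty$, one can take $p=1$.
\end{lemma}

\begin{proof}
Write $\gamma=s_n\cdots s_1$ with $n=|\gamma|\geq1$ and $s_i\in S$. Set
\[
 f_i:=\sigma(s_i),\qquad \psi_i:=f_i\circ\cdots\circ f_1,\qquad u_i:=f_n\circ\cdots\circ f_{i+1}.
\]
Fix $x\in M$. Suppose that $T_i$ and $e_i$ are multilinear maps with values in $\R^N$ satisfying
\begin{equation}\label{eq:recursion}
 T_1=e_1,\qquad T_{i+1}=Df_{i+1}(\psi_i(x))\,T_i+e_{i+1}\quad\text{for }1\leq i<n.
\end{equation}
The chain rule gives $T_n=e_n+\sum_{i<n}Du_i(\psi_i(x))\,e_i$. The maps $u_i$ belong to $\sigma(\Gamma)$, so their derivatives are uniformly bounded. Therefore
\begin{equation}\label{eq:duhamel}
 |T_n|\leq C\sum_{i=1}^n|e_i|.
\end{equation}

For $1\leq j\leq k$, the Fa\`a di Bruno formula reads
\begin{equation}\label{eq:faa}
 D^j(f\circ\psi)=Df(\psi)\,D^j\psi+P_j(f,\psi).
\end{equation}
Here $P_1=0$. For $j\geq2$, the expression $P_j$ is a finite sum of terms $D^lf(\psi)[D^{j_1}\psi,\dots,D^{j_l}\psi]$ with $2\leq l\leq j$ and $1\leq j_1,\dots,j_l\leq j-1$. Define
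\[
 \beta_j(n):=1+\max_{|\gamma'|\leq n}\|\sigma(\gamma')\|_{C^j}.
\]
For $2\leq j\leq k$, the tensors $T_i=D^j\psi_i(x)$ satisfy \eqref{eq:recursion} with $|e_i|\leq C\beta_{j-1}(n)^j$. By \eqref{eq:duhamel},
\[
 \beta_j(n)\leq Cn\,\beta_{j-1}(n)^j.
\]
Since $\beta_1$ is bounded, it follows that $\beta_k$ grows at most polynomially.

Now fix a second point $y\in M$ and take $T_i=D^k\psi_i(y)-D^k\psi_i(x)$. By \eqref{eq:faa}, the recursion \eqref{eq:recursion} holds with
\[
 e_{i+1}=\big(Df_{i+1}(\psi_i(y))-Df_{i+1}(\psi_i(x))\big)D^k\psi_i(y)
 +P_k(f_{i+1},\psi_i)(y)-P_k(f_{i+1},\psi_i)(x).
\]
The derivatives of $f_{i+1}$ of order at most $k$ are $\alpha$-H\"older, and the maps $\psi_i$ are uniformly Lipschitz. The derivatives of $\psi_i$ of order at most $k-1$ are Lipschitz with constant $C\beta_k(n)$. Hence $|e_i|\leq C\beta_k(n)^k|x-y|^\alpha$ for all $i$, and \eqref{eq:duhamel} yields
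\[
 |D^k\sigma(\gamma)(y)-D^k\sigma(\gamma)(x)|\leq Cn\,\beta_k(n)^k|x-y|^\alpha.
\]
Both assertions follow.
\end{proof}

\subsection{Regularity of the conjugacy}

Let $\sigma=h\pi h^{-1}$ be a $C^r$ action, where $h$ is a $C^1$ diffeomorphism. For $g\in K$, set $\bar\sigma(g):=hgh^{-1}$. This defines an action of $K$ with $\bar\sigma(\pi(\gamma))=\sigma(\gamma)$, and
\begin{equation}\label{eq:C1}
 \|\bar\sigma(g)\|_{C^1}\leq C,\qquad \|\bar\sigma(g)-\bar\sigma(g')\|_{C^0}\leq C\|g-g'\|.
\end{equation}

\begin{proposition}\label{prop:K}
The maps $\bar\sigma(g)$, $g\in K$, are uniformly bounded in $C^k$ and depend continuously on $g$ in that topology. There is a constant $C$ such that
\begin{equation}\label{eq:log}
 |D^k\bar\sigma(g)(x)-D^k\bar\sigma(g)(y)|\leq C|x-y|^\alpha\log\Big(e+\frac1{|x-y|}\Big)
\end{equation}
for all $g\in K$ and all distinct $x,y\in M$.
\end{proposition}

\begin{proof}
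All constants in this proof are independent of $g$. By Lemma~\ref{lem:density}, we can choose $\gamma_j\in\Gamma$ with $|\gamma_j|\leq Cj$ and $\|\pi(\gamma_j)-g\|\leq2^{-j}$. By \eqref{eq:C1} and Lemma~\ref{lem:growth}, the differences $w_j:=\sigma(\gamma_{j+1})-\sigma(\gamma_j)$ satisfy
\[
 \|w_j\|_{C^0}\leq C2^{-j},\qquad \|w_j\|_{C^r}\leq Cj^p.
\]
The second inequality in \ref{F3} gives $\|w_j\|_{C^k}\leq C2^{-\nu j}$, where $\nu:=\alpha/(2r)$. As $\sigma(\gamma_j)\to\bar\sigma(g)$ uniformly, we conclude that $\bar\sigma(g)$ is of class $C^k$ and that
\begin{equation}\label{eq:tail}
 \|\bar\sigma(g)-\sigma(\gamma_j)\|_{C^k}\leq C2^{-\nu j}.
\end{equation}
Taking $j=1$ gives the uniform $C^k$ bound.

In particular, $\sigma(\Gamma)$ is bounded in $C^k$. Lemma~\ref{lem:growth} therefore applies with $p=1$, and $\|\sigma(\gamma_j)\|_{C^r}\leq Cj$. Together with \eqref{eq:tail}, this gives
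\[
 |D^k\bar\sigma(g)(x)-D^k\bar\sigma(g)(y)|\leq Cj|x-y|^\alpha+C2^{-\nu j}\qquad\text{for every }j\geq1.
\]
We obtain \eqref{eq:log} by choosing the least $j\geq1$ with $2^{-\nu j}\leq|x-y|^\alpha$.

Finally, $\bar\sigma(K)$ is precompact in $C^k$ by the Arzel\`a--Ascoli theorem. Since $g\mapsto\bar\sigma(g)$ is continuous in $C^0$, it is also continuous in $C^k$.
\end{proof}

The given conjugacy $h$ need not be better than $C^1$, because the centralizer of $\pi$ may contain rough diffeomorphisms. We replace it by an averaged one.

\begin{proof}[Proof of Theorem~\ref{thm:B}]
We begin with (i). Let $\sigma=h\pi h^{-1}$ be as above. Choose a smooth map $\psi:M\to\R^N$ with $\|\psi-h^{-1}\|_{C^1}\leq\eta$, and define
\[
 F(x):=\int_Kg^{-1}\psi\big(\bar\sigma(g)(x)\big)\,dm(g)\in\R^N.
\]
By Proposition~\ref{prop:K} and the chain rule, the integrands are uniformly bounded in $C^{r,\log}$, so $F$ is of class $C^{r,\log}$. The invariance of the Haar measure gives
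\[
 F\circ\bar\sigma(g)=g\circ F\qquad\text{for all }g\in K.
\]
Moreover, $g^{-1}\circ h^{-1}\circ\bar\sigma(g)=h^{-1}$, so \eqref{eq:C1} implies $\|F-h^{-1}\|_{C^1}\leq C\eta$.

For small $\eta$, the map $\varphi:=\Pi\circ F$ is therefore well defined and $C^1$-close to $h^{-1}$. It is thus a diffeomorphism of $M$, of class $C^{r,\log}$. Since $\Pi$ commutes with $K$, we have
\[
 \varphi\circ\sigma(\gamma)=\pi(\gamma)\circ\varphi\qquad\text{for all }\gamma\in\Gamma.
\]
The function $t^\alpha\log(e+1/t)$ is comparable to a modulus on bounded intervals, so $\varphi^{-1}$ is also of class $C^{r,\log}$ by \ref{F1}. This proves the first assertion of (i). The second follows from the Fisher--Margulis theorem with $0<\kappa<r-1$, which supplies a $C^1$ conjugacy.

For (ii), Lemma~\ref{lem:admissible} provides $R$-admissible balls of radius $t_R=e^{-bR}$. Then $R\,t_R^{r-1}\to0$, and \eqref{eq:mu} gives
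\[
 \frac{R\,t_R^\alpha}{\mu(t_R)}=\frac{t_R^\alpha\log(1/t_R)}{b\,\mu(t_R)}\longrightarrow\infty.
\]
The conclusion follows from Proposition~\ref{prop:baire}.
\end{proof}

\section{Loss of the invariant metric in class $C^1$. Proof of Theorem~\ref{thm:C}.}\label{sec:C}

We return to an arbitrary finitely generated group $\Gamma$ and take $r=1$. The space $\mathcal X^1$ is the one defined in Section~\ref{sec:A}.

\begin{proof}[Proof of Theorem~\ref{thm:C}]
Each $G_n$ is a continuous function on $\mathcal X^1$, and $1\leq G_{n+n'}\leq G_nG_{n'}$. Consequently,
\[
 \lim_{n\to\infty}\frac1n\log G_n(\sigma)=\inf_{n\geq1}\frac1n\log G_n(\sigma).
\]
This limit is a nonnegative upper semicontinuous function of $\sigma$. It vanishes at the smooth conjugates of $\pi$, so its zero set is a dense $G_\delta$ subset of $\mathcal X^1$.

It remains to show that each of the closed sets
\[
 E_L:=\{\sigma\in\mathcal X^1:G_n(\sigma)\leq La_n\text{ for all }n\geq1\}
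\]
has empty interior. Suppose that one of them does not. As in the proof of Proposition~\ref{prop:baire}, we find a smooth diffeomorphism $H$ and a number $\eps>0$ such that $Hh\pi h^{-1}H^{-1}\in E_L$ for all the diffeomorphisms $h$ of Lemma~\ref{lem:perturbation} with this $\eps$. Conjugation by $H$ changes $G_n$ by a bounded factor. Hence
\[
 G_R(h\pi h^{-1})\leq L'a_R,
\]
where $L'$ is independent of $R$ and $h$. On the other hand, Lemmas~\ref{lem:perturbation}(ii) and~\ref{lem:distortion}(i) give
\[
 G_R(h\pi h^{-1})\geq ce^{\eps R}
\]
when $h$ is built from an $R$-admissible ball. The constant $c>0$ only accounts for the passage from the chart to the Riemannian norm. As $\frac1R\log a_R\to0$, these two bounds are incompatible for large $R$.

By the Baire category theorem, a generic $\sigma\in\mathcal X^1$ has uniform subexponential growth of derivatives and lies in none of the sets $E_L$. Such actions exist in every neighborhood of $\pi$. Their derivatives are unbounded. Since any two continuous metrics on $M$ are comparable, they preserve no continuous metric.
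\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:zimmer}]
We use a standard arithmetic lattice. The field $E=\mathbb Q(\sqrt[3]2)$ has one real place and one complex place. Let $\mathbf G$ be the special unitary group of the Hermitian form $\sum_{j=1}^nz_j\bar z_j$ for the quadratic extension $E(i)/E$. Its group of points is $\mathrm{SU}(n)$ at the real place and $\mathrm{SL}(n,\C)$ at the complex place.

By the theorem of Borel and Harish-Chandra \cite{BHC}, the group $\Gamma=\mathbf G(\mathcal O_E)$ is a lattice in $\mathrm{SU}(n)\times\mathrm{SL}(n,\C)$. It is cocompact, because the compactness of the first factor makes $\mathbf G$ anisotropic over $E$. Both projections are injective on $\Gamma$. The second identifies $\Gamma$ with a cocompact lattice in $\mathrm{SL}(n,\C)$, which is infinite and finitely generated. The first gives a faithful isometric action $\pi$ of $\Gamma$ on $\mathbb S^{2n-1}\subset\C^n$.

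Apply Theorem~\ref{thm:C} to $\pi$. The resulting action belongs to $\mathcal X^1$, so it preserves volume.
\end{proof}

\section{Further remarks and extensions}\label{sec:further}

Fisher and Margulis also prove that small $C^r$ perturbations of $\pi$ preserve a Riemannian metric of class $C^{r-1-\kappa}$ \cite[Theorem~1.2]{FM05}. Pulling back the metric of $M$ by the conjugacy in Theorem~\ref{thm:B}(i) gives an invariant metric whose derivatives of order $k-1$ have modulus of continuity $O(t^\alpha\log(1/t))$. The loss cannot be removed here either.

\begin{proposition}
If $r\geq2$, a $C^r$ action satisfying \eqref{eq:unbounded} preserves no Riemannian metric of class $C^{r-1}$.
\end{proposition}

\begin{proof}
Suppose that it preserves such a metric, with Christoffel symbols $\Theta_{ij}^l\in C^{r-2}$. The first derivatives of the maps $f=\sigma(\gamma)$ are then uniformly bounded. In a finite atlas, these maps satisfy
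\[
 \partial_i\partial_jf^l=\sum_p\Theta_{ij}^p\,\partial_pf^l-\sum_{p,q}(\Theta_{pq}^l\circ f)\,\partial_if^p\,\partial_jf^q.
\]
This identity bounds the second derivatives. Differentiating it repeatedly gives a $C^r$ bound independent of $\gamma$, contrary to \eqref{eq:unbounded}.
\end{proof}

The quasi-affine actions studied in \cite{FM09} include products of a linear Anosov action on a torus with an isometric action. Such products must also lose regularity.

\begin{proposition}
Let $\pi_0$ be a smooth action of $\Gamma$ on a closed manifold $Y$ whose image contains an Anosov diffeomorphism. Let $\pi$ be a smooth isometric action on $M$ with infinite image. Then $\pi_0\times\pi$ is not locally rigid in $\Diff^r(Y\times M)$ for any $r\in[1,\infty)$.
\end{proposition}

\begin{proof}
Take $\sigma$ as in Theorem~\ref{thm:A}. Suppose that a $C^r$ diffeomorphism $\varphi=(\varphi_1,\varphi_2)$ satisfies
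\[
 \varphi\circ(\pi_0\times\pi)(\gamma)=(\pi_0\times\sigma)(\gamma)\circ\varphi\qquad\text{for all }\gamma\in\Gamma.
\]
If $x,x'\in M$ are close, the orbits of $(y,x)$ and $(y,x')$ under $\pi_0\times\pi$ stay close. By uniform continuity, so do the $\pi_0$-orbits of $\varphi_1(y,x)$ and $\varphi_1(y,x')$. Anosov diffeomorphisms are expansive, so these two points coincide. Since $M$ is connected, $\varphi_1$ does not depend on $x$.

Each map $\varphi_y:=\varphi_2(y,\cdot)$ is therefore an embedding of $M$ into itself, and hence a diffeomorphism. For a fixed $y$, we have
\[
 \sigma(\gamma)=\varphi_{\pi_0(\gamma)y}\circ\pi(\gamma)\circ\varphi_y^{-1}.
\]
The right-hand side is bounded in $C^r$ uniformly in $\gamma$, which contradicts \eqref{eq:unbounded}.
\end{proof}

In class $C^1$, no isometric factor is needed. The following statement applies, for example, to the linear action of $\mathrm{SL}(n,\Z)$ on the torus $\mathbb T^n$, $n\geq2$.

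\begin{proposition}
Let $\pi$ be a smooth volume-preserving action of $\Gamma$ on $M$. Assume that $\pi(\Gamma)$ is infinite and that some point of $M$ has trivial stabilizer in $\pi(\Gamma)$. Then every $C^1$-neighborhood of $\pi$ contains a $C^1$ action that preserves no continuous positive density. In particular, $\pi$ is not locally rigid in $\Diff^1(M)$.
\end{proposition}

\begin{proof}
Choose a chart centered at a point $x_0$ with trivial stabilizer. Let $\chi:\R\to[0,1]$ be smooth, equal to $1$ on $(-\infty,-2]$ and to $0$ on $[-1,\infty)$. For $T\geq1$, we replace the field $V$ of Section~\ref{sec:lemma} by
\[
 V(y):=-\chi(T^{-1}\log|y|)\,y.
\]
Then $DV=-\chi I+O(1/T)$. Take $r=1$ and $B=B(x_0,t)$. For $|\tau|\leq1$, the variational equation gives
\[
 D\Phi_B^\tau(x)=\lambda(x,\tau)I+O(1/T),\qquad |\log\lambda(x,\tau)|\leq|\tau|.
\]
Scalar matrices commute with all linear maps. Hence, for $|g|\leq R$ and $|\tau|\leq\eps\leq1$,
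\[
 \|g\Phi_B^\tau g^{-1}-\id\|_{C^1}\leq C\eps+C_R(T^{-1}+t),
\]
where $C$ does not depend on $R$. Given $R$ and $\eps$, choose $T$ large and $t$ small, so that the last term is at most $\eps$ and $B$ is $R$-admissible.

Define $h$ by \eqref{eq:tent}. As in Lemma~\ref{lem:perturbation}, for $s\in\pi(S)$ the map $s^{-1}hsh^{-1}$ equals $g\Phi_B^{\tau_g}g^{-1}$ on each $gB$ with $|g|\leq R$, where $|\tau_g|\leq\eps$, and it is the identity elsewhere. Thus $\|hsh^{-1}-s\|_{C^1}\leq C\eps$, uniformly in $R$. If $|g|=R$, then $hgh^{-1}=g\Phi_B^{-\eps R}$ on $B$. Since $g$ preserves volume, the Jacobian of this map at $x_0$ is $e^{d\eps R}$.

Now work in the $C^1$-closure of the set of all smooth conjugates of $\pi$. Conjugation by a fixed diffeomorphism changes the logarithm of the Jacobian by a bounded amount. The argument of Proposition~\ref{prop:baire} therefore shows that the closed sets
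\[
 \Big\{\sigma:\ \sup_{\gamma\in\Gamma}\|\log\Jac\sigma(\gamma)\|_{C^0}\leq L\Big\}
\]
are nowhere dense. An action outside all of them preserves no continuous positive density, so it is not $C^1$-conjugate to $\pi$.
\end{proof}

For $r>1$, this last argument breaks down, because conjugation by a non-conformal linear map can greatly increase the $C^r$ norm of a localized vector field. Our method does not decide whether the linear action of $\mathrm{SL}(n,\Z)$ on $\mathbb T^n$, $n\geq3$, is locally rigid in $\Diff^r(\mathbb T^n)$ for $1<r<\infty$.

\end{document}
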